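\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\dH{\dim_{\mathcal{H}}}
\def\cH{\mathcal{H}}
\def\cE{\mathcal{E}}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{On the exceptional set of radial projections in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi^x(y)=(y-x)/|y-x|$ be the radial projection from $x\in\R^d$, $d\geq2$. For a Borel set $E\subset\R^d$ and $0<\tau\leq\min\{\dH E,d-1\}$, we prove that
$$\dH\{x\in\R^d:\dH\pi^x(E)<\tau\}\leq\max\{\lceil\tau\rceil-1,\ 2\tau-\dH E\},$$
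provided the dimension of $E$ cannot be lowered by removing a $\lceil\tau\rceil$-plane. We also treat the remaining sets $E$. The bound is sharp in every dimension and for every $\tau>\dH E-1$; for smaller $\tau$ the exceptional set is empty. It extends the planar theorem of Cs\"ornyei and Stull, and improves estimates of Liu, Bright--Gan, Orponen--Shmerkin--Wang and Ren. The main step is a proof of a conjecture of Orponen, Shmerkin and Wang: if a Frostman measure of exponent greater than $d-2$ vanishes on hyperplanes, then its typical two-dimensional slice vanishes on lines.
\end{abstract}
\maketitle

\section{Introduction}
Let $d\geq 2$. The radial projection from a point $x\in\R^d$ is the map
$$\pi^x:\R^d\setminus\{x\}\to S^{d-1},\qquad \pi^x(y)=\frac{y-x}{|y-x|}.$$
We abbreviate $\pi^x(E\setminus\{x\})$ to $\pi^x(E)$. This paper concerns the size of the exceptional sets
$$\cE_\tau(E)=\{x\in\R^d:\dH\pi^x(E)<\tau\},\qquad 0<\tau\leq\min\{\dH E,d-1\},$$
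of a Borel set $E\subset\R^d$. Since $\dH\pi^x(E)\geq\dH E-1$ for every $x$, only $\tau>\dH E-1$ is of interest.

The subject goes back to Marstrand \cite{Mar54}. When $\dH E>d-1$, Mattila and Orponen \cite{MO16} and Orponen \cite{Orp18, Orp19} showed that $\cH^{d-1}(\pi^x(E))>0$ outside a set of dimension at most $2(d-1)-\dH E$. For smaller sets, the work of Peres and Schlag \cite{PS00} gives $\dH\cE_\tau(E)\leq\tau+1$. Liu \cite{Liu21} proved that
\begin{equation}\label{Liu}
\dH\cE_{\dH E}(E)\leq 2(d-1)-\dH E\quad\text{if }\dH E\in(d-2,d-1],
\end{equation}
and conjectured that the right side can be replaced by $\lceil\dH E\rceil$ whenever $0<\dH E\leq d-1$. His conjecture was confirmed by Bright and Gan \cite{BG} and by Orponen, Shmerkin and Wang \cite{OSW}. These authors also proved (see \cite{BFR} for further proofs) that for an integer $1\leq k\leq d-1$,
\begin{equation}\label{BG}
\dH\cE_\tau(E)\leq\max\{k+\tau-\dH E,\,0\}\quad\text{if }\tau\leq k<\dH E\leq k+1.
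\end{equation}

The bound in Liu's conjecture is attained by subsets of a $k$-plane, and one can do better once this example is excluded. Ren \cite[Theorem 1.1]{Ren23}, extending the planar result of \cite{OSW}, showed that for Borel sets $E,F$ of dimension at most $k$, with $F$ not contained in a $k$-plane,
\begin{equation}\label{Ren}
\sup_{x\in F}\dH\pi^x(E)\geq\min\{\dH E,\dH F\}.
\end{equation}
For $\cE_\tau(E)$ this corresponds to the exponent $\tau$. In the plane, Cs\"ornyei and Stull \cite{CS25} lowered the exponent to $\max\{0,2\tau-\dH E\}$, using the Furstenberg set theorem of Ren and Wang \cite{RW}. For \emph{orthogonal} projections of $\R^d$ onto hyperplanes, the sharp exponent was found by Cholak, Cs\"ornyei, Lutz, Lutz, Mayordomo and Stull \cite{CCLLMS}. Up to a projective transformation, their theorem covers centres $x$ that lie in a fixed hyperplane disjoint from $E$. To our knowledge, \eqref{BG} and \eqref{Ren} are the best available estimates for unrestricted centres when $d\geq3$ and $\tau>1$.

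We obtain the sharp estimate for all $d$ and $\tau$. To account for flat sets, put
$$\alpha_k(E)=\inf\{\dH(E\setminus W): W\text{ is an affine $k$-plane}\}.$$
Note that $\alpha_k(E)=\dH E$ whenever $\dH E>k$.

\begin{thm}\label{main}
Let $E\subset\R^d$, $d\geq2$, be a Borel set, let $0<\tau\leq\min\{\dH E,d-1\}$, and let $k=\lceil\tau\rceil$.
\begin{enumerate}
\item[(i)] If $\alpha_k(E)\geq\tau$, then
$$\dH\{x\in\R^d:\dH\pi^x(E)<\tau\}\leq\max\{k-1,\ 2\tau-\alpha_k(E)\}.$$
\item[(ii)] If $\alpha_k(E)<\tau$, then $\cE_\tau(E)$ is an affine $k$-plane.
\end{enumerate}
\end{thm}

The theorem can also be phrased in terms of a given set of centres.

\begin{cor}\label{bilinear}
Let $1\leq k\leq d-1$ and let $E\subset\R^d$ be a Borel set. If $F\subset\R^d$ is not contained in a $k$-plane and $\dH F>k-1$, then
$$\sup_{x\in F}\dH\pi^x(E)\geq\min\Big\{\dH E,\ \frac{\dH E+\dH F}{2},\ k\Big\}.$$
\end{cor}

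Suppose $\alpha_k(E)=\dH E$. The bound in (i) is then optimal for every $\tau>\dH E-1$ (Section \ref{discussion}). At $\tau=\dH E$ it replaces the right side of \eqref{Liu} by $\dH E$; this endpoint agrees with Ren's theorem and cannot be lowered. Throughout the range $\dH E-1<\tau<\min\{\dH E,k\}$, our bound is strictly smaller than both the exponent in \eqref{BG} and Ren's exponent $\tau$. For example, let $d=3$, $\dH E=\alpha_2(E)=1.8$ and $\tau=1.5$. The bounds for $\dH\cE_\tau(E)$ are $2.2$ from \eqref{Liu}, $2$ from Liu's conjecture, $1.5$ from \eqref{Ren}, and $1.2$ from Theorem \ref{main}.

\subsection{Radial projections and sliced measures}
We deduce Theorem \ref{main} from the planar theorem of \cite{CS25}, by projecting to $\R^{k+1}$ and then slicing with $2$-planes. This scheme is due to Shmerkin and Wang \cite{SW} and was used again in \cite{OSW}; related reductions appear in \cite{CCLLMS, CS26}. For $k=1$ no slicing is needed. For $k\geq2$ there is a known obstacle: the slices of $E$ and of the set of centres might lie on a common line, and then the planar theorem gives nothing. Our second result removes this obstacle. Here $I_s$ is the $s$-energy and $\mu_W$ is the slice of $\mu$ by $W$; both are recalled in Section \ref{prelim}.

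\begin{thm}\label{slices}
Let $d\geq3$ and $s,t>d-2$. Let $\mu,\nu$ be compactly supported finite Borel measures on $\R^d$ with $I_s(\mu),I_t(\nu)<\infty$. Suppose that $\mu(H)\nu(H)=0$ for every affine hyperplane $H$. Then for almost every affine $2$-plane $W$,
$$\mu_W(\ell)\,\nu_W(\ell)=0\quad\text{for every line }\ell.$$
\end{thm}

Orponen, Shmerkin and Wang \cite[Conjecture 1.10]{OSW} conjectured that if a Frostman measure of exponent $t>d-2$ vanishes on hyperplanes, then almost none of its non-trivial two-dimensional slices gives \emph{full} mass to a line. The case $\mu=\nu$ of Theorem \ref{slices} proves this, and shows that lines receive no mass at all. Partial results were obtained by Shmerkin and Wang \cite[Proposition 6.8]{SW}, for $t>d-1-\frac1{d-1}-\eta(d)$, and by Ren \cite[Corollary 1.2]{Ren23}, when the dimension of the support is close to the energy exponent.

The proof of Theorem \ref{slices} uses rectifiability rather than incidence estimates. If the slices of $\nu$ give mass to lines through $x$, then the radial projection of $\nu$ from $x$ has slices with atoms. By a Besicovitch--Federer argument, $\nu$ then gives mass to a $C^1$ cone with vertex $x$. Cones with different vertices must be tangent at $\nu$-almost every common point, so the vertices lie in a hyperplane. Rectifiability criteria for general measures with atomic slices are due to Tasso \cite{Tasso}. We claim no novelty for the criterion we use (Proposition \ref{BF}), but we prove it in full.

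\medskip
\noindent{\bf Notation.} We write $X\lesssim Y$ if $X\leq CY$ with $C$ depending only on the dimensions, and $X\approx Y$ if also $Y\lesssim X$. Balls $B(x,r)$ are closed, $A(\delta)$ is the closed $\delta$-neighborhood of $A$, and $v_m$ is the volume of the unit ball of $\R^m$.

Measures on $\R^d$ are finite, Borel and compactly supported, with total mass $\|\mu\|$. We say $\mu$ \emph{charges} $A$ if $\mu(A)>0$. A $C^1$ hypersurface is an embedded $C^1$ submanifold of codimension one, not necessarily closed.

The Grassmannian $G(d,n)$ carries the invariant probability measure $\gamma$, and $P_V$ is the orthogonal projection onto $V$. ``Almost every affine $n$-plane'' means $V+a$ for $\gamma$-almost every $V\in G(d,n)$ and Lebesgue almost every $a\in V^\perp$.

\section{Preliminaries}\label{prelim}
\subsection{Frostman measures}
The facts in this subsection are in \cite[Chapters 8 and 9]{Mat95}. Write $I_s(\mu)=\iint|x-y|^{-s}\,d\mu(x)\,d\mu(y)$. If $A$ is Borel and $0<s<\dH A$, there is a nonzero measure $\mu$ with $\supp\mu\subset A$ and $I_s(\mu)<\infty$. Conversely, a nonzero measure on $\R^d$ with finite $s$-energy charges no Borel set of dimension less than $s$, and necessarily $s<d$.

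Let $1\leq n<d$. If $0<s<n$ and $I_s(\mu)<\infty$, then $I_s((P_V)_*\mu)<\infty$ for almost every $V\in G(d,n)$. If $I_n(\mu)<\infty$, then $(P_V)_*\mu$ has a density for almost every $V\in G(d,n)$, and
\begin{equation}\label{L2}
\int\|(P_V)_*\mu\|_{L^2(V)}^2\,d\gamma(V)\lesssim I_n(\mu).
\end{equation}
We also use the elementary estimate
\begin{equation}\label{gr}
\gamma\{V\in G(d,n):\dist(z,V)\leq\delta\}\approx\min\{1,\delta/|z|\}^{d-n},\qquad z\neq0.
\end{equation}

\subsection{Sliced measures}
Let $\lambda$ be a measure and $W$ an affine plane of codimension $m$. The slice of $\lambda$ by $W$ is the weak limit
$$\lambda_W=\lim_{\delta\to0}\frac{\lambda|_{W(\delta)}}{v_m\delta^m},$$
when this exists as a finite measure. It is supported in $W\cap\supp\lambda$. The limit may be taken along rational $\delta$, so $W\mapsto\lambda_W$ is a Borel map with a Borel domain.

Fix a subspace $V$ of codimension $m$. Disintegrate $\lambda$ over $P_{V^\perp}$, with conditional probabilities $\eta_a$, and let $f$ be the density of the absolutely continuous part of $(P_{V^\perp})_*\lambda$. By the Lebesgue differentiation theorem, $\lambda_{V+a}$ exists and equals $f(a)\eta_a$ for almost every $a\in V^\perp$. By the same theorem, for each Borel set $A$,
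\begin{equation}\label{slice-A}
\lambda_{V+a}(A)=\lim_{\delta\to0}\frac{\lambda(A\cap(V+a)(\delta))}{v_m\delta^m}\quad\text{for a.e. }a\in V^\perp.
\end{equation}
It follows that
\begin{equation}\label{null}
\text{if $\lambda(A)=0$ or $\cH^m(A)=0$, then $\lambda_{V+a}(A)=0$ for a.e. $a\in V^\perp$.}
\end{equation}
(In the second case almost every $V+a$ misses $A$.) Finally, by \cite[Theorem 10.7]{Mat95},
\begin{equation}\label{slice-energy}
\text{if $s>m$ and $I_s(\lambda)<\infty$, then $I_{s-m}(\lambda_W)<\infty$ for a.e. $W$.}
\end{equation}

\begin{lem}\label{both}
Let $m=d-2\geq1$, and let $\mu,\nu$ be nonzero measures on $\R^d$ with finite $m$-energy. Then the affine $2$-planes $W$ with $\mu_W\neq0$ and $\nu_W\neq0$ form a set of positive measure.
\end{lem}
\begin{proof}
For almost every $V\in G(d,2)$, the functions $f_V(a)=\|\mu_{V+a}\|$ and $g_V(a)=\|\nu_{V+a}\|$ are the densities of the projections of $\mu$ and $\nu$ to $V^\perp$. Let $g_V^\delta(a)$ be the average of $g_V$ over $B(a,\delta)$. Then $\|g_V^\delta\|_2\leq\|g_V\|_2$ and $g_V^\delta\to g_V$ in $L^2$. By \eqref{L2} and dominated convergence,
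\begin{align*}
\iint f_Vg_V\,da\,d\gamma(V)&=\lim_{\delta\to0}\iint f_Vg_V^\delta\,da\,d\gamma(V)\\
&=\lim_{\delta\to0}\iint\frac{\gamma\{V:\dist(x-y,V)\leq\delta\}}{v_m\delta^m}\,d\mu(x)\,d\nu(y).
\end{align*}
The supports are bounded, so this is positive by \eqref{gr}.
\end{proof}

\subsection{Hausdorff dimension of radial projections}
The next lemma is standard.

\begin{lem}\label{borel}
Let $K\subset\R^d$ be compact.
\begin{enumerate}
\item[(a)] For $u>0$ and $1\leq n\leq d$, the set of $(x,V)\in\R^d\times G(d,n)$ with $\cH^u(\pi^x(K)\cap V)=0$ is Borel. In particular $\cE_\tau(K)$ is Borel.
\item[(b)] If $\tau>d-2\geq1$ and $\cH^\tau(\pi^x(K))=0$, then $\cH^{\tau-(d-2)}(\pi^x(K)\cap V)=0$ for almost every $V\in G(d,2)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The set $\pi^x(K)\cap V$ is the union of the compact sets
$$S_j(x,V)=V\cap\pi^x(\{y\in K:|y-x|\geq1/j\}),\qquad j\geq1.$$
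An open set containing $S_j(x,V)$ also contains $S_j(x',V')$ for all $(x',V')$ close to $(x,V)$. Hence the Hausdorff content $\cH^u_\infty(S_j(x,V))$ is upper semicontinuous in $(x,V)$. The set in question is the set where all these functions vanish. For the last assertion take $n=d$ and rational $u<\tau$.

(b) Cover $\pi^x(K)$ by balls $B(\omega_i,r_i)$ with $\omega_i\in S^{d-1}$ and $\sum r_i^\tau<\epsilon$. The $(\tau-d+2)$-dimensional content of $\pi^x(K)\cap V$ is at most the sum of $(2r_i)^{\tau-d+2}$ over those $i$ with $\dist(\omega_i,V)\leq r_i$. By \eqref{gr}, the $\gamma$-integral of this sum is at most a constant times $\epsilon$. Let $\epsilon\to0$.
\end{proof}

The only deep result used in the proof of Theorem \ref{main} is the following.

\begin{thm}[Cs\"ornyei--Stull {\cite[Theorem 1.3]{CS25}}]\label{CS}
Let $X,Y\subset\R^2$ be Borel sets with $\dH X>0$. Put $Y'=Y$ if $X$ is not contained in a line, and $Y'=Y\setminus\ell$ if $X$ is contained in a line $\ell$. Then
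$$\sup_{x\in X}\dH\pi^x(Y)\geq\min\Big\{\dH Y',\ \frac{\dH X+\dH Y'}{2},\ 1\Big\}.$$
\end{thm}

\section{From lines in slices to hyperplanes in $\R^d$}\label{framework}
This section proves Theorem \ref{slices}.

\subsection{Atoms of slices}
\begin{prop}\label{BF}
Let $m\geq1$, and let $\lambda$ be a measure on $\R^{m+1}$ that charges no $C^1$ hypersurface. Then $\lambda_L$ has no atoms for almost every affine line $L$.
\end{prop}

As mentioned above, this is a statement of the kind proved in \cite{Tasso}. Our argument adapts the classical proof of the Besicovitch--Federer theorem \cite[Section 3.3]{Fed69}, \cite[Chapters 15 and 18]{Mat95}. Step 1 is a form of the Mickle--Rad\'o density lemma, and Step 2 is Federer's two-cone covering argument.

\begin{proof}
Give $G(m+1,1)$ the metric $\sin\angle(\theta,\theta')$. Then $\gamma(B(\theta,\beta))\approx\beta^m$ for $0<\beta\leq1$. For $p\in\R^{m+1}$ and $\theta\in G(m+1,1)$, define
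$$C(p,\theta,\beta,r)=\{q: 0<|q-p|\leq r,\ \dist(q,p+\theta)\leq\beta|q-p|\},$$
$$D(p,\theta)=\lim_{\rho\to0}\ \limsup_{\beta\to0}\ \sup_{0<r\leq\rho}\frac{\lambda(C(p,\theta,\beta,r))}{(\beta r)^m}.$$
The function $D$ is Borel, since by monotonicity the parameters may be taken rational. We will often use that $C(p,\theta,\beta,r)$ lies in the $\beta r$-neighborhood of the line $p+\theta$.

\medskip
\emph{Step 1. For every $p$, we have $D(p,\theta)=0$ for almost every $\theta$ such that $\lambda_{p+\theta}$ exists.}

Fix $p$ and $\epsilon>0$. Let $\Theta_j$ be the Borel set of directions $\theta$ for which the slice by $L=p+\theta$ exists and
\begin{equation}\label{Theta}
\lambda(L(\delta))\leq j\delta^m\ \text{ for all }\delta>0,\qquad\lambda_L(B(p,1/j)\setminus\{p\})\leq\epsilon.
\end{equation}
Every $\theta$ for which the slice exists belongs to some $\Theta_j$. By inner regularity and the Lebesgue density theorem, it suffices to show that $D(p,\theta)\lesssim\epsilon$ whenever $\theta\in K$ is a density point of a compact set $K\subset\Theta_j$.

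For $0<r\leq1/j$, define a measure on $G(m+1,1)$ by
$$\psi_r(S)=r^{-m}\lambda\{q:0<|q-p|\leq r,\ \R(q-p)\in S\}.$$
Then $\psi_r(B(\theta',\beta))=r^{-m}\lambda(C(p,\theta',\beta,r))$, so \eqref{Theta} gives
\begin{equation}\label{crude}
\psi_r(B(\theta',\beta))\leq j\beta^m\qquad(\theta'\in K,\ \beta>0).
\end{equation}

We first estimate $\psi_r$ on $K$. Let $\theta'\in K$, $L=p+\theta'$ and $0<\kappa<1$, and let $Z$ be the closed annulus $\{q:\kappa r\leq|q-p|\leq r\}$. Then
$$\lambda(C(p,\theta',\beta,r))\leq j(\kappa\beta r)^m+\lambda(Z\cap L(\beta r)).$$
Since $Z$ is closed, weak convergence and \eqref{Theta} give
$$\limsup_{\beta\to0}\beta^{-m}\psi_r(B(\theta',\beta))\leq j\kappa^m+v_m\lambda_L(Z)\leq j\kappa^m+v_m\epsilon.$$
Letting $\kappa\to0$, we see that $\psi_r$ has upper $m$-density $\lesssim\epsilon$ at every point of $K$. Hence $\psi_r|_K\lesssim\epsilon\gamma$ by the usual density theorem (see \cite[Theorem 6.9]{Mat95}). In particular,
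\begin{equation}\label{onK}
\psi_r(B(\theta,\beta)\cap K)\lesssim\epsilon\beta^m.
\end{equation}

Next we estimate $\psi_r$ off $K$. Let $\beta<1/4$. By the $5r$-covering lemma there are points $\theta_i\in B(\theta,\beta)\setminus K$, with $h_i=\dist(\theta_i,K)\in(0,\beta]$, such that the balls $B(\theta_i,h_i/2)$ are disjoint and the balls $B(\theta_i,5h_i/2)$ cover $B(\theta,\beta)\setminus K$. Each small ball lies in $B(\theta,2\beta)\setminus K$. Each large ball lies in a ball of radius $4h_i$ centred in $K$. So \eqref{crude} yields
\begin{equation}\label{offK}
\psi_r(B(\theta,\beta)\setminus K)\leq j\sum_i(4h_i)^m\lesssim j\,\gamma(B(\theta,2\beta)\setminus K).
\end{equation}
The right side does not depend on $r$, and it is $o(\beta^m)$ because $\theta$ is a density point of $K$. Adding \eqref{onK} and \eqref{offK} gives $D(p,\theta)\lesssim\epsilon$.

\medskip
\emph{Step 2. The atoms.}

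By Step 1 and Fubini's theorem, for almost every $\theta$ the set
$$N_\theta=\{p:\lambda_{p+\theta}\text{ exists and }D(p,\theta)>0\}$$
is $\lambda$-null. Fix such a $\theta$. For the rest of the proof, $L$ ranges over lines parallel to $\theta$. By \eqref{null}, for almost every $L$ the measure $\lambda_L$ is carried by $\{p:D(p,\theta)=0\}$.

Let $\epsilon>0$. The set $\{p:D(p,\theta)=0\}$ is covered by countably many Borel sets $A$, each having a number $\rho>0$ such that $\diam A\leq\rho/2$ and
\begin{equation}\label{cones}
\lambda(C(p,\theta,\beta,r))\leq\epsilon(\beta r)^m\qquad(p\in A,\ 0<\beta,r\leq\rho).
\end{equation}
We claim that $\lambda_L(A)\lesssim\epsilon$ for each such $A$ and almost every $L$. It follows that for almost every $L$, every atom of $\lambda_L$ has mass $\lesssim\epsilon$. Letting $\epsilon\to0$ along a sequence then proves the proposition.

To prove the claim, let $A_n$ be the set of $p\in A$ with $A\cap C(p,\theta,1/n,\infty)=\emptyset$. Any $p,q\in A_n$ satisfy $|p-q|\leq n|P_{\theta^\perp}(p-q)|$, so $A_n$ lies in a Lipschitz graph $\Gamma_n$ over $\theta^\perp$. Apart from an $\cH^m$-null set, $\Gamma_n$ is covered by countably many $C^1$ hypersurfaces \cite[Theorem 15.21]{Mat95}, and these are $\lambda$-null. By \eqref{null}, $\lambda_L(\bigcup_n\Gamma_n)=0$ for almost every $L$.

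Take a line $L$ with this property for which \eqref{slice-A} holds, and suppose $\lambda_L(A)>0$. Then there is a point $p\in A\cap L$ that lies in no $A_n$. For $0<\beta\leq\rho/8$, put
$$h=\sup\{|q-p|:q\in A\cap C(p,\theta,\beta,\infty)\}\in(0,\rho/2],$$
and choose $q\in A\cap C(p,\theta,\beta,\infty)$ with $|q-p|>h/2$.

Let $z\in A\cap L(\beta h)$. If $|z-p|>h$, then $z\in C(p,\theta,\beta,\infty)$, contrary to the definition of $h$. So $|z-p|\leq h$ and $|z-q|\leq2h$. Also, $z$ is within $2\beta h$ of both lines $p+\theta$ and $q+\theta$, and at least one of $|z-p|$, $|z-q|$ exceeds $h/4$. Therefore
$$A\cap L(\beta h)\subset C(p,\theta,8\beta,2h)\cup C(q,\theta,8\beta,2h),$$
and \eqref{cones} gives $\lambda(A\cap L(\beta h))\leq2\epsilon(16\beta h)^m$. Since $\beta h\to0$ as $\beta\to0$, the limit in \eqref{slice-A} is $\lesssim\epsilon$, as claimed.
\end{proof}

\subsection{Cones with a typical vertex}
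Call a $C^1$ hypersurface of $\R^d$ \emph{conical at $x$} if all its affine tangent hyperplanes contain $x$.

\begin{lem}\label{tangent}
Let $\mu,\nu$ be as in Theorem \ref{slices}. For $\mu$-almost every $x$, the measure $\nu$ charges no $C^1$ hypersurface that is conical at $x$.
\end{lem}
\begin{proof}
Choose countably many $C^1$ hypersurfaces $\Sigma_i$ whose union $R$ has the largest possible $\nu$-measure. Then $\nu(\Sigma\setminus R)=0$ for every $C^1$ hypersurface $\Sigma$. For $y\in R$, let $H_y$ be the affine tangent hyperplane at $y$ of the first $\Sigma_i$ containing $y$. The map $y\mapsto H_y$ is Borel.

Let $\Sigma$ be any $C^1$ hypersurface. The points of $\Sigma\cap\Sigma_i$ at which the two tangent hyperplanes differ form a $C^1$ submanifold of dimension $d-2$. This set is $\nu$-null because $t>d-2$. Hence
\begin{equation}\label{same-tangent}
\text{$\nu$-a.e. $y\in\Sigma$ lies in $R$, and $H_y$ is tangent to $\Sigma$ at $y$.}
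\end{equation}

Since $s>d-2$, two distinct hyperplanes meet in a $\mu$-null set. So $\mu$ charges only countably many hyperplanes, and by hypothesis their union is $\nu$-null. As $y\in H_y$, it follows that $\mu(H_y)=0$ for $\nu$-almost every $y\in R$. By Fubini's theorem,
$$\nu\{y\in R:x\in H_y\}=0\quad\text{for $\mu$-a.e. }x.$$
For such an $x$, \eqref{same-tangent} shows that every $\Sigma$ conical at $x$ is $\nu$-null.
\end{proof}

\subsection{Proof of Theorem \ref{slices}}
Put $m=d-2$. Let $\mathcal B$ be the set of $(x,V)\in\R^d\times G(d,2)$ such that $\nu_{x+V}$ exists and charges $\ell\setminus\{x\}$ for some line $\ell$ through $x$. This set is Borel. Indeed, let $\eta$ range over measures on $\supp\nu$, with the weak topology. By compactness of the set of directions, the pairs $(x,\eta)$ such that $\eta\{y\in\ell:|y-x|\geq1/j\}\geq1/j$ for some line $\ell\ni x$ form a closed set for each $j$.

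Fix a point $x$ satisfying the conclusion of Lemma \ref{tangent}. We show that
\begin{equation}\label{goal}
(x,V)\notin\mathcal B\quad\text{for almost every }V\in G(d,2).
\end{equation}
After a translation, $x=0$. The open sets $\{y:|y_i|>1/j\}$, with $1\leq i\leq d$ and $j\geq1$, cover $\R^d\setminus\{0\}$. So it suffices to fix one of them, say $U$, and to show that for almost every $V$ for which $\nu_V$ exists, $\nu_V(\ell\cap U)=0$ for all lines $\ell\subset V$ through $0$.

Let $H=\{y:y_i=1\}\cong\R^{m+1}$, and define
$$\Phi:\{y:y_i\neq0\}\to H,\quad\Phi(y)=y/y_i,\qquad\lambda=\Phi_*(\nu|_U).$$
The measure $\lambda$ has compact support. If $\Gamma$ is a $C^1$ hypersurface of $H$, then $\Phi^{-1}(\Gamma)$ is a $C^1$ hypersurface of $\R^d$ that is conical at $0$, so $\lambda(\Gamma)=0$. Thus Proposition \ref{BF} applies to $\lambda$. The map $V\mapsto V\cap H$ is a diffeomorphism from an open subset of full measure in $G(d,2)$ onto the space of affine lines in $H$. Hence, for almost every $V$, the set $L=V\cap H$ is a line, and $\lambda_L$ exists and has no atoms.

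Fix such a $V$ for which $\nu_V$ exists. If $y\in U\cap V(\delta)$, then $\Phi(y)\in H\cap V(j\delta)$. Since $V$ is transversal to $H$, there is a constant $M=M(V,j)$ with
$$\Phi(U\cap V(\delta))\subset L(M\delta)\qquad(\delta>0).$$
Let $\ell\subset V$ be a line through $0$ that meets $U$, and let $p$ be the point where it meets $H$. For $\rho>0$, the set $O=\{y\in U:|\Phi(y)-p|<\rho\}$ is open and contains $\ell\cap U$. By weak convergence,
\begin{align*}
\nu_V(\ell\cap U)&\leq\liminf_{\delta\to0}\frac{\nu(O\cap V(\delta))}{v_m\delta^m}\\
&\leq\limsup_{\delta\to0}\frac{\lambda(B(p,\rho)\cap L(M\delta))}{v_m\delta^m}\leq M^m\lambda_L(B(p,\rho)).
\end{align*}
The right side tends to $0$ as $\rho\to0$. This proves \eqref{goal}.

By \eqref{goal} and Fubini's theorem, the set $\mathcal B^V=\{x:(x,V)\in\mathcal B\}$ is $\mu$-null for almost every $V$. By \eqref{null} and \eqref{slice-energy}, for almost every $W=V+a$ we have $\mu_W(\mathcal B^V)=0$, and $\nu_W$ has no atoms. If such a $\nu_W$ charges a line $\ell$, then $\ell\subset W$ and every point of $\ell$ belongs to $\mathcal B^V$. Hence $\mu_W(\ell)=0$. \qed

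\section{Proof of Theorem \ref{main}}
We first prove a statement for pairs of measures.

\begin{prop}\label{pair}
Let $1\leq k\leq d-1$ and $s,t>k-1$. Let $\mu,\nu$ be nonzero measures on $\R^d$ with $I_s(\mu),I_t(\nu)<\infty$, such that $\mu(W)\nu(W)=0$ for every affine $k$-plane $W$. Then
\begin{equation}\label{pair-bound}
\sup_{x\in\supp\mu}\dH\pi^x(\supp\nu)\geq\min\Big\{t,\ \frac{s+t}{2},\ k\Big\}.
\end{equation}
\end{prop}
\begin{proof}
Write $K=\supp\nu$.

\medskip
\emph{Case 1: $d=2$.} Here $k=1$. Apply Theorem \ref{CS} with $X=\supp\mu$ and $Y=K$. We have $\dH X\geq s>0$ and $\dH Y\geq t$. If $X$ lies in a line $\ell$, then $\nu(\ell)=0$, so also $\dH(Y\setminus\ell)\geq t$.

\medskip
\emph{Case 2: $d=k+1\geq3$.} Put $m=d-2=k-1$. If \eqref{pair-bound} fails, there is a number $\tau$ with
\begin{equation}\label{tau}
m<\tau<\min\Big\{t,\ \frac{s+t}{2},\ k\Big\}
\end{equation}
such that $\cH^\tau(\pi^x(K))=0$ for all $x\in\supp\mu$. By Lemma \ref{borel} and Fubini's theorem, for almost every $V\in G(d,2)$,
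\begin{equation}\label{small}
\cH^{\tau-m}(\pi^x(K)\cap V)=0
\end{equation}
for $\mu$-almost every $x$. By Lemma \ref{both}, \eqref{slice-energy}, Theorem \ref{slices} and \eqref{null}, there is a $2$-plane $W=V+a$ such that:
\begin{itemize}
\item $\mu_W$ and $\nu_W$ are nonzero;
\item $I_{s-m}(\mu_W)$ and $I_{t-m}(\nu_W)$ are finite;
\item $\mu_W(\ell)\nu_W(\ell)=0$ for every line $\ell$;
\item \eqref{small} holds for $\mu_W$-almost every $x$.
\end{itemize}
Restrict $\mu_W$ to a compact subset of $W$ of positive measure on which \eqref{small} holds everywhere. For $x\in W$ we have $\pi^x(\supp\nu_W)\subset\pi^x(K)\cap V$. So Case 1, applied inside $W$, gives
$$\tau-m\geq\min\Big\{t-m,\ \frac{s+t}{2}-m,\ 1\Big\}.$$
This contradicts \eqref{tau}.

\medskip
\emph{Case 3: $d>k+1$.} We may assume $s,t<k+1$. Indeed, both exponents exceed $k-1$, so an exponent that is at least $k+1$ can be lowered to slightly less than $k+1$ without changing the right side of \eqref{pair-bound}.

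We claim that $\mu^{k+1}\times\nu$-almost every tuple $(x_0,\dots,x_k,y)$ is affinely independent. Neither measure charges a $(k-1)$-plane. So $x_0,\dots,x_k$ almost surely span a $k$-plane, and $\nu$ charges only countably many $k$-planes. The union of the latter is $\mu$-null by hypothesis, and so almost surely does not contain $x_0$. The plane spanned by $x_0,\dots,x_k$ is therefore almost surely $\nu$-null, which proves the claim.

An affinely independent $(k+2)$-tuple stays independent under $P_V$ for almost every $V\in G(d,k+1)$. By Fubini's theorem we can choose $P=P_V$ so that the image of almost every tuple is independent, and also
$$I_s(P_*\mu)<\infty,\qquad I_t(P_*\nu)<\infty.$$
No $k$-plane of $V$ is charged by both $P_*\mu$ and $P_*\nu$, since such a plane would produce a set of dependent tuples of positive measure. So Case 1 or Case 2 applies to $P_*\mu$ and $P_*\nu$, whose supports are $P(\supp\mu)$ and $P(K)$.

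Finally, $\pi^{Px}(P(K))$ is the image of $\pi^x(K)\setminus\ker P$ under the locally Lipschitz map $\omega\mapsto P\omega/|P\omega|$. Thus $\dH\pi^x(K)\geq\dH\pi^{Px}(P(K))$, and \eqref{pair-bound} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Write $\alpha=\alpha_k(E)$ and $b=\max\{k-1,2\tau-\alpha\}$, and suppose that $\dH\cE_\tau(E)>b$. The set $\cE_\tau(E)$ is a countable union of sets $\cE_{\tau'}(E)$ with $k-1<\tau'<\tau$, so $\dH\cE_{\tau'}(E)>b$ for one such $\tau'$. Choose $s,t$ with
$$b<s<\dH\cE_{\tau'}(E),\qquad\max\{\tau',\ \alpha-2(\tau-\tau')\}<t<\alpha.$$
Then $s,t>k-1$ and
\begin{equation}\label{choice}
\tau'<\min\Big\{t,\ \frac{s+t}{2},\ k\Big\}.
\end{equation}

There is a compact set $K\subset E$ such that
\begin{equation}\label{nonflat}
\dH(K\setminus W)>t\quad\text{for every $k$-plane }W.
\end{equation}
To find it, take a compact $K_1\subset E$ with $\dH K_1>t$. If \eqref{nonflat} fails for $K_1$ and some plane $W_1$, then $\dH(K_1\cap W_1)>t$. In that case let $K=K_1\cup K_2$, where $K_2\subset E\setminus W_1$ is compact with $\dH K_2>t$. Now \eqref{nonflat} holds for $W=W_1$ because of $K_2$. It holds for $W\neq W_1$ because $\dH(W\cap W_1)\leq k-1<t$.

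The set $\cE_{\tau'}(K)$ contains $\cE_{\tau'}(E)$ and is Borel by Lemma \ref{borel}. So there is a nonzero measure $\mu$ with $\supp\mu\subset\cE_{\tau'}(K)$ and $I_s(\mu)<\infty$. We choose a nonzero measure $\nu$ with $I_t(\nu)<\infty$ as follows.
\begin{itemize}
\item If $\mu$ charges no $k$-plane, take any such $\nu$ supported in $K$.
\item If $\mu$ charges a $k$-plane $W_0$, replace $\mu$ by $\mu|_{W_0}$. The new measure charges no other $k$-plane, since $s>k-1$. Using \eqref{nonflat}, take $\nu$ supported in $K\setminus W_0$.
\end{itemize}
In both cases $\mu(W)\nu(W)=0$ for all $k$-planes $W$. By Proposition \ref{pair} and \eqref{choice}, some $x\in\supp\mu$ has $\dH\pi^x(K)>\tau'$. This contradicts $\supp\mu\subset\cE_{\tau'}(K)$.

(ii) Let $W$ be a $k$-plane with $\dH(E\setminus W)<\tau$. Then $\dH(E\cap W)=\dH E\geq\tau$. If $x\notin W$, then $\pi^x$ is locally bi-Lipschitz on $W$, so $x\notin\cE_\tau(E)$. If $x\in W$, then $\pi^x(E\cap W)$ lies in a sphere of dimension $k-1<\tau$, while $\dH\pi^x(E\setminus W)<\tau$ because $\pi^x$ is locally Lipschitz. So $\cE_\tau(E)=W$.
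\end{proof}

\begin{proof}[Proof of Corollary \ref{bilinear}]
Write $t=\dH E$ and $s=\dH F$; we may assume $t>0$. If $t\leq k-1$, replace $k$ by $\lceil t\rceil$. The hypotheses persist, and the claimed bound equals $t$ both before and after. So we may assume $t>k-1$.

If $\alpha_k(E)<t$, then $\dH(E\cap W)=t$ for some $k$-plane $W$, and any $x\in F\setminus W$ has $\dH\pi^x(E)\geq t$. If $\alpha_k(E)=t$, let $k-1<\tau<\min\{t,\frac{s+t}2,k\}$. Theorem \ref{main} gives $\dH\cE_\tau(E)\leq\max\{k-1,2\tau-t\}<s$, so $F\not\subset\cE_\tau(E)$.
\end{proof}

\section{Discussion}\label{discussion}
We now check that Theorem \ref{main}(i) cannot be improved. The examples come from orthogonal projections.

\begin{prop}\label{sharp}
Let $d\geq2$, $0<t\leq d$, $\max\{0,t-1\}<\tau\leq\min\{t,d-1\}$ and $k=\lceil\tau\rceil$. For every $\epsilon>0$ there is a Borel set $E\subset\R^d$ with $\dH E=\alpha_k(E)=t$ and
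$$\dH\cE_\tau(E)>\max\{k-1,\ 2\tau-t\}-\epsilon.$$
\end{prop}
\begin{proof}
The main theorem of \cite{CCLLMS} states that, in this range of parameters, the supremum of
$$\dH\{\theta\in G(d,1):\dH P_{\theta^\perp}(A)<\tau\}$$
over analytic sets $A\subset\R^d$ of dimension $t$ equals $\max\{k-1,2\tau-t\}$. Take a set $A$ that comes within less than $\epsilon$ of this value. Passing to a subset, we may assume that $A$ is a countable union of compact sets. After permuting coordinates, we may also discard the directions contained in $\{y_d=0\}$ without lowering the dimension of the exceptional set.

Replacing each compact piece of $A$ by finitely many translates of it changes neither $\dH A$ nor any $\dH P_{\theta^\perp}(A)$. So we may assume that $A$ lies in the half-space $\{y_d>0\}$, and we may pass to
$$A'=A\cup\bigcup_{i=1}^d(A+e_i).$$
We have $\alpha_k(A')=t$. Indeed, if $\dH(A\setminus W)<t$ for a $k$-plane $W$, choose $e_i$ not parallel to $W$. Then $(A\cap W)+e_i$ is a $t$-dimensional subset of $A'\setminus W$.

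Write $y=(y',y_d)$, and let $E=T(A')$, where $T(y)=(y',1)/y_d$. The map $T$ is a projective involution of the half-space, so $\dH E=\alpha_k(E)=t$. For $u\in\R^{d-1}$,
$$T(y)-(u,0)=y_d^{-1}(y'-y_du,\,1).$$
The linear map $y\mapsto y'-y_du$ has kernel $\theta=\R(u,1)$. Hence $\dH\pi^{(u,0)}(E)=\dH P_{\theta^\perp}(A')$. Since $u\mapsto\R(u,1)$ is locally bi-Lipschitz, the proposition follows.
\end{proof}

In these examples the bad centres lie in a hyperplane. So Theorem \ref{main} says that allowing centres anywhere in $\R^d$ does not increase the largest possible dimension of the exceptional set, apart from the effect of flat sets $E$. Stronger conclusions need further hypotheses. For orthogonal projections, Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} obtain them under non-concentration of the directions at every scale.

Finally, our reduction to the plane is qualitative. It gives a new derivation of \eqref{Ren} from the planar theory, but it does not give discretized estimates such as those in \cite{Ren23}, because Theorem \ref{slices} provides no rate of decay for the mass of $\mu_W$ and $\nu_W$ near lines.

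\begin{thebibliography}{99}

\bibitem{BFR} P. Bright, Y. Fu and K. Ren, \emph{Radial projections in $\R^n$ revisited}, arXiv:2406.09707.

\bibitem{BG} P. Bright and S. Gan, \emph{Exceptional set estimates for radial projections in $\R^n$}, arXiv:2208.03597.

\bibitem{CCLLMS} P. Cholak, M. Cs\"ornyei, N. Lutz, P. Lutz, E. Mayordomo and D. M. Stull, \emph{Bounding the dimension of exceptional sets for orthogonal projections}, Proc. Amer. Math. Soc. 154 (2026), 4257--4266; arXiv:2411.04959.

\bibitem{CSWZ} A. Cohen, P. Shmerkin, H. Wang and D. Zakharov, \emph{Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.

\bibitem{CS25} M. Cs\"ornyei and D. M. Stull, \emph{Improved bounds for radial projections in the plane}, arXiv:2508.18228.

\bibitem{CS26} M. Cs\"ornyei and D. M. Stull, \emph{Hyperplane incidences and distance sets in higher dimensions}, arXiv:2609.38742.

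\bibitem{Fed69} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{Liu21} B. Liu, \emph{On Hausdorff dimension of radial projections}, Rev. Mat. Iberoam. 37 (2021), 1307--1319.

\bibitem{Mar54} J. M. Marstrand, \emph{Some fundamental geometrical properties of plane sets of fractional dimensions}, Proc. London Math. Soc. (3) 4 (1954), 257--302.

\bibitem{Mat95} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{MO16} P. Mattila and T. Orponen, \emph{Hausdorff dimension, intersections of projections and exceptional plane sections}, Proc. Amer. Math. Soc. 144 (2016), 3419--3430.

\bibitem{Orp18} T. Orponen, \emph{A sharp exceptional set estimate for visibility}, Bull. Lond. Math. Soc. 50 (2018), 1--6.

\bibitem{Orp19} T. Orponen, \emph{On the dimension and smoothness of radial projections}, Anal. PDE 12 (2019), 1273--1294.

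\bibitem{OSW} T. Orponen, P. Shmerkin and H. Wang, \emph{Kaufman and Falconer estimates for radial projections and a continuum version of Beck's theorem}, Geom. Funct. Anal. 34 (2024), 164--201; arXiv:2209.00348.

\bibitem{PS00} Y. Peres and W. Schlag, \emph{Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. 102 (2000), 193--251.

\bibitem{Ren23} K. Ren, \emph{Discretized radial projections in $\R^d$}, arXiv:2309.04097.

\bibitem{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.

\bibitem{SW} P. Shmerkin and H. Wang, \emph{On the distance sets spanned by sets of dimension $d/2$ in $\R^d$}, arXiv:2112.09044.

\bibitem{Tasso} E. Tasso, \emph{Besicovitch--Federer projection theorem for measures}, arXiv:2511.12636.

\end{thebibliography}

\end{document}
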